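\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\tr}{\operatorname{tr}}

\title{Market Clearing with Complementary Goods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the excess demand that must be tolerated in markets for indivisible goods with $\Delta$-substitutes preferences. Nguyen and Vohra proved that some prices clear the market for every good up to $2(\Delta-1)$ units. We show that
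\[
O(\sqrt{\Delta})
\]
units suffice, for any number of agents and goods and in the presence of income effects, and that this order is sharp. The proof rests on a Shapley--Folkman theorem in the maximum norm, which extends the Koml\'os bound from segments to a class of polytopes of unbounded diameter. It combines a spectral barrier method with the orthogonal projections onto the faces of the polytopes.
\end{abstract}

\maketitle

\section{History and results}\label{intro}

When goods are indivisible, there may be no prices at which demand equals supply. Since the work of Starr~\cite{St69} and Arrow and Hahn~\cite{AH71}, a standard remedy has been to look for prices at which the mismatch is small.

An {\em economy} consists of $d$ goods with supply vector $q\in\Z_+^d$, and $n$ agents. At prices $p\in\R_+^d$, agent $i$ demands a nonempty set of bundles $D_i(p)\subseteq\{0,1,\dots,\kappa\}^d$. Coordinates of vectors are written as $p^{(1)},\dots,p^{(d)}$. We always assume that
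\begin{itemize}
\item[(D1)] each $D_i$ has a closed graph;
\item[(D2)] for some $\bar p>0$, no demanded bundle contains a good priced at $\bar p$ or more.
\end{itemize}
For instance, agent $i$ may choose $z$ from a set of bundles containing $0$ so as to maximize $U_i(z,\langle p,z\rangle)$, where $U_i$ is continuous and decreasing in the payment and $U_i(z,\bar p)<U_i(0,0)$. In particular, income effects are allowed.

Prices $p$ and bundles $z_i\in D_i(p)$ form an {\em equilibrium with error $E\geq 0$} if for every good $j$,
\begin{equation}\label{clearing}
\sum_{i\in[n]}z_i^{(j)}\leq q^{(j)}+E,\qquad\text{and}\qquad \sum_{i\in[n]}z_i^{(j)}\geq q^{(j)}-E\ \text{ whenever }p^{(j)}>0.
\end{equation}
That is, they form a competitive equilibrium once the supply of each good is changed by at most $E$ units.

With quasilinear utilities, error $0$ is attainable for gross substitutes, by Kelso and Crawford~\cite{KC82}. The same holds for concave valuations of a unimodular demand type, by Danilov, Koshevoy and Murota~\cite{DKM01} and Baldwin and Klemperer~\cite{BK19}. Both conditions restrict the edges of the polytopes $\conv D_i(p)$. Nguyen and Vohra~\cite{NV24} used these edges to measure complementarity. For $\kappa=1$, an agent has {\em $\Delta$-substitutes preferences} if, at all prices, moving along an edge of $\conv D_i(p)$ adds at most $\Delta$ goods and removes at most $\Delta$ goods.

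\begin{question}[Excess demand under complementarities]\label{question}
What is the least error that can be guaranteed in every economy with $\Delta$-substitutes preferences?
\end{question}

The answer is bounded independently of $n$ and $d$. To our knowledge, the following is the best previous estimate of this kind.

\begin{theorem}[Nguyen, Vohra~\cite{NV24}]\label{NV}
Every economy with $\Delta$-substitutes preferences has an equilibrium with error $2(\Delta-1)$.
\end{theorem}

This is a relative of the linear discrepancy bound of Beck and Fiala~\cite{BF81}. The latter was recently lowered to a square root through the solution of the Koml\'os problem; other proofs are given in~\cite{KL26,Ho26}.

\begin{theorem}[Guo, Fang, Lu~\cite{GFL1}]\label{Komlos}
Any vectors $v_1,\dots,v_n\in\R^d$ of Euclidean norm at most $1$ have a signed sum of maximum norm at most $3\sqrt{2\pi}$.
\end{theorem}

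By the rounding technique of~\cite{LSV86,BDGL19}, Theorem~\ref{Komlos} bounds the error in terms of the Euclidean {\em diameters} of the sets $D_i(p)$. This does not answer Question~\ref{question}, because $\Delta$ only controls edges. An agent who wants any half of a list of $2N$ disjoint packages, each consisting of $\Delta$ goods, has $\Delta$-substitutes preferences, while her demand set may have diameter $\sqrt{2N\Delta}$. We prove that the answer is nevertheless $\Theta(\sqrt\Delta)$.

\begin{theorem}[Market Clearing for $\Delta$-Substitutes]\label{main}
Every economy with $\Delta$-substitutes preferences has an equilibrium with error $1600\sqrt\Delta$. For each $\Delta\geq2$, there is such an economy, with quasilinear utilities, in which every equilibrium has error at least $\sqrt\Delta/6-1/2$.
\end{theorem}

The constant has not been optimized, and Theorem~\ref{NV} remains the better bound for moderate $\Delta$. The upper bound is the case $\kappa=1$, $\rho=\sqrt{2\Delta}$ of a statement about arbitrary demand types.

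\begin{theorem}[Market Clearing for Demand Types]\label{types}
Suppose that every edge of every $\conv D_i(p)$ is parallel to a nonzero integer vector of Euclidean norm at most $\rho$, where $\rho\geq 1$. Then there is an equilibrium with error $1110\,\kappa\rho$. Moreover, there is a lottery over such equilibria, all with the same prices, whose expected allocation satisfies \eqref{clearing} with $E=0$.
\end{theorem}

Behind these results is a geometric theorem. For a nonempty face $F$ of a polytope $P\subset\R^d$, possibly $F=P$, let $\Pi_F$ be the orthogonal projection onto $\lin(F-F)$. Let $e_1,\dots,e_d$ be the standard basis.

\begin{definition}
A polytope $P\subset\R^d$ is {\em thin} if for every face $F$ of $P$ and every $j\in[d]$,
\[
\max_{x,y\in F}\big(x^{(j)}-y^{(j)}\big)\leq\|\Pi_Fe_j\|_2.
\]
\end{definition}

\begin{theorem}[Shapley--Folkman in Maximum Norm]\label{thin}
Let $P_1,\dots,P_n\subset\R^d$ be thin polytopes, and let $x_i\in P_i$. Then $(x_1,\dots,x_n)$ is a convex combination of tuples $(z_1,\dots,z_n)$ in which each $z_i$ is a vertex of $P_i$ and
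\[
\Big\|\sum_{i\in[n]}z_i-\sum_{i\in[n]}x_i\Big\|_\infty\leq1110.
\]
\end{theorem}

Segments of length at most $1$ are thin, so Theorem~\ref{thin} contains Theorem~\ref{Komlos} up to the constant. A $0/1$ polytope of any diameter is also thin, once it is scaled so that its edges have length at most $1$. For general polytopes short edges do not suffice, as the center of a large regular polygon with unit sides shows.

Our proof of Theorem~\ref{thin} is self-contained, but it takes several ideas from discrepancy theory. Keeping the largest eigenvalue of a weighted Gram matrix of squared rows bounded is the idea of the spectral signing algorithm of Guo, Fang and Lu~\cite{GFL2}; see also Akbas and Sra~\cite{AS26}. Holding the heavy coordinates fixed goes back to~\cite{BF81}, and slacks with a variance term appear in Bansal, Laddha and Vempala~\cite{BLV22}. These arguments work with a fixed list of columns. In a polytope there is no such list, since the available edge directions change from face to face. The new ingredient is to use symmetric operators on the spaces $\lin(F-F)$ in place of weights on columns. This gives an eigenvalue that cannot increase on passing to a smaller face.

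The method also applies to markets without money. Here agent $i$ strictly ranks a set $X_i\subseteq\{0,1\}^d$ containing $0$, and buys her favorite bundle within a budget of artificial currency. For bundles of at most $k$ goods, Budish~\cite{Bu11} showed that nearly equal budgets allow an excess demand of Euclidean norm at most $\sqrt{kd/2}$, that is, $O(\sqrt k)$ per good in the quadratic mean. The bounds for every single good in~\cite{NPV16,NTV25} are linear in~$k$.

\begin{theorem}[Market Clearing with Nearly Equal Budgets]\label{budgets}
Suppose that all bundles in $X_1,\dots,X_n$ have at most $k$ goods, and let $\beta>0$. Then there are prices, and budgets in $[1,1+\beta]$, such that the favorite affordable bundles satisfy \eqref{clearing} with $E=1600\sqrt k$. If $k\geq2$ and $\beta\leq1/k$, then no error smaller than $\sqrt k/6-1/2$ can be guaranteed.
\end{theorem}

In this last setting the diameters are bounded, so the upper estimate could also be derived from Theorem~\ref{Komlos}.

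We close with a few pointers to related work. Discrepancy rounding subject to polyhedral constraints was studied by Bansal and Nagarajan~\cite{BN16} and by Bansal~\cite{Ba19}. Lotteries over nearly feasible allocations were constructed by Nguyen, Peivandi and Vohra~\cite{NPV16}. Small changes of capacities also restore stability and fairness in matching markets; see Nguyen and Vohra~\cite{NV18}, Cs\'aji~\cite{Cs25}, and Cembrano, Moraga and Verdugo~\cite{CMV25}.

\section{Reducing to Vertex Approximation}\label{reduction}

In this section we derive the upper bounds for markets from Theorem~\ref{thin}. The first step is the classical fixed point argument for the convexified economy.

\begin{lemma}\label{kakutani}
For $p\in[0,\bar p]^d$ and $i\in[n]$, let $K_i(p)\subseteq[0,\kappa]^d$ be nonempty and convex. Suppose that each $K_i$ has a closed graph, and that $x^{(j)}=0$ whenever $x\in K_i(p)$ and $p^{(j)}=\bar p$. Then some $p$ and some $x_i\in K_i(p)$ satisfy \eqref{clearing} with $E=0$.
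\end{lemma}

\begin{proof}
Map $(p,x_1,\dots,x_n)$ to the set of those $(p',x_1',\dots,x_n')$ for which $x_i'\in K_i(p)$ and $p'$ maximizes $\langle p',\sum_ix_i-q\rangle$ over $[0,\bar p]^d$. Kakutani's theorem gives a fixed point. There, a good in excess demand would have price $\bar p$ and hence zero demand, which is impossible. A good in excess supply has price $0$.
\end{proof}

The second step is to recognize thin polytopes.

\begin{lemma}\label{examples}
A polytope $P\subset\R^d$ is thin in each of the following cases:
\begin{itemize}
\item[(i)] $P$ has Euclidean diameter at most $1$;
\item[(ii)] $P\subseteq[0,1/\rho]^d$, and every edge of $P$ is parallel to a nonzero integer vector of Euclidean norm at most $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x,y\in F$ we have $x^{(j)}-y^{(j)}=\langle x-y,\Pi_Fe_j\rangle$, which gives (i). For (ii), we may assume that the $j$th coordinate is not constant on $F$. The graph of $F$ is connected, so some edge of $F$ is parallel to an integer vector $v$ with $v^{(j)}\neq0$ and $\|v\|_2\leq\rho$. Then
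\[
\|\Pi_Fe_j\|_2\geq\frac{|\langle v,\Pi_Fe_j\rangle|}{\|v\|_2}=\frac{|v^{(j)}|}{\|v\|_2}\geq\frac1\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{types}]
There are finitely many bundles, so (D1) gives $D_i(p')\subseteq D_i(p)$ for all $p'$ close to $p$. Hence $K_i(p)=\conv D_i(p)$ has a closed graph. Take $p$ and $x_i$ from Lemma~\ref{kakutani}. The polytopes $K_i(p)/(\kappa\rho)$ are thin by Lemma~\ref{examples}(ii), and the vertices of $K_i(p)$ belong to $D_i(p)$. Theorem~\ref{thin} provides the required lottery.
\end{proof}

Since $1110\sqrt2<1600$, the upper bound of Theorem~\ref{main} follows.

\begin{proof}[Proof of the upper bound in Theorem~\ref{budgets}]
We use random budgets, as in~\cite{NTV25}. Let $\varphi_i(p,b)$ be the favorite bundle of agent $i$ among those of price at most $b$, and put
\[
x_i(p)=\frac1\beta\int_1^{1+\beta}\varphi_i(p,b)\,db.
\]
Given $p$, the function $\varphi_i(\cdot,b)$ is constant near $p$ for all but finitely many $b$. Thus $x_i$ is continuous, by dominated convergence. Apply Lemma~\ref{kakutani} with $K_i(p)=\{x_i(p)\}$ and $\bar p=2+\beta$. At the resulting prices, $x_i(p)$ lies in
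\[
P_i=\conv\{\varphi_i(p,b):\ b\in[1,1+\beta]\},
\]
which has diameter at most $\sqrt{2k}$. Lemma~\ref{examples}(i) and Theorem~\ref{thin} yield vertices $z_i=\varphi_i(p,b_i)$ satisfying \eqref{clearing} with $E=1110\sqrt{2k}$.
\end{proof}

\section{The Case of Thin Polytopes}\label{thinproof}

We now turn to Theorem~\ref{thin}. Let $\tau\in\R^d$ be the sum of the given points, and fix the constants
\[
B=170,\qquad R=430.
\]

Informally, we push the points into smaller and smaller faces. A coordinate of their sum is held equal to that of $\tau$ as long as the current faces leave it much room to move. Afterwards it is {\em released}, and a barrier keeps it close to its target. A single polytope that accounts for a large part of the remaining freedom of a coordinate is no longer {\em tracked} in that coordinate, and its error is paid for separately.

Formally, a {\em stage} consists of faces $F_i$ of $P_i$ for $i\in[n]$, a set $J\subseteq[d]$ of released coordinates, and, for each $j\in J$, a set $I_j\subseteq[n]$ of tracked indices and a number $c_j$. These data are subject to condition \eqref{untracked} below. We write
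\[
F=F_1\times\dots\times F_n,\quad r=\dim F,\quad T_i=\lin(F_i-F_i),\quad \Pi_i=\Pi_{F_i},\quad \pi_{ij}=\|\Pi_ie_j\|_2^2,
\]
and we let $[a_{ij},b_{ij}]$ be the range of the $j$th coordinate on $F_i$. Taking traces and using thinness gives
\begin{equation}\label{basic}
\sum_{i\in[n]}\sum_{j\in[d]}\pi_{ij}=r,\qquad b_{ij}-a_{ij}\leq\sqrt{\pi_{ij}}.
\end{equation}
The {\em mass} of $j\in J$ is $m_j=\sum_{i\in I_j}\pi_{ij}$. We require of every stage that
\begin{equation}\label{untracked}
\Big|\sum_{i\notin I_j}x_i^{(j)}+c_j-\tau^{(j)}\Big|\leq2B\big(2-\sqrt{m_j}\big)\qquad\text{for all }j\in J\text{ and }x\in F.
\end{equation}

For $x\in F$, $j\in J$ and $\sigma\in\{\pm1\}$, define the tracked error, the variance and the slack by
\[
y_j(x)=\sum_{i\in I_j}x_i^{(j)}-c_j,\qquad V_j(x)=\sum_{i\in I_j}\big(x_i^{(j)}-a_{ij}\big)\big(b_{ij}-x_i^{(j)}\big),
\]
\begin{equation}\label{slack}
s_{j,\sigma}(x)=R-\sigma y_j(x)-B\,\frac{V_j(x)+m_j}{\sqrt{m_j}}.
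\end{equation}
By \eqref{basic}, $0\leq V_j(x)\leq m_j/4$. When $m_j=0$, the fraction in \eqref{slack} is taken to be $0$, and the slack is constant on $F$.

Let $\Y$ be the space of tuples $Y=(Y_1,\dots,Y_n)$ of symmetric $d\times d$ matrices with $Y_i=\Pi_iY_i\Pi_i$. We equip it with the inner product $\langle Y,Z\rangle=\sum_i\tr(Y_iZ_i)$, and we put
\[
\tr Y=\sum_{i\in[n]}\tr Y_i,\qquad \ell_j(Y)=\sum_{i\in I_j}\langle Y_ie_j,e_j\rangle\quad(j\in J).
\]
If all slacks at $x$ are positive, we define a quadratic form on $\Y$ by
\begin{equation}\label{Q}
Q_x(Y)=\sum_{j\in J}\sum_{\sigma=\pm1}\frac{\ell_j(Y)^2}{s_{j,\sigma}(x)^4}+\frac18\sum_{j\notin J}\sum_{i\in[n]}\|Y_ie_j\|_2^2+\frac{(\tr Y)^2}{8nd}.
\end{equation}
The second term reserves room for the coordinates still to be released, and the third will make the largest eigenvalue simple. Each of these two terms is at most $\|Y\|^2/8$.

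\begin{definition}
A point $x\in F$ is {\em feasible} for the stage if
\begin{itemize}
\item[(i)] $\sum_ix_i^{(j)}=\tau^{(j)}$ for every $j\notin J$;
\item[(ii)] $s_{j,\sigma}(x)>0$ for every $j\in J$ and $\sigma=\pm1$;
\item[(iii)] $Q_x(Y)\leq\|Y\|^2$ for every $Y\in\Y$.
\end{itemize}
\end{definition}

We record two observations. First, the tuple $Y=(\Pi_1,\dots,\Pi_n)$ has $\|Y\|^2=r$ and $\ell_j(Y)=m_j$. Hence every feasible point satisfies
\begin{equation}\label{average}
\sum_{j\in J}\sum_{\sigma=\pm1}\frac{m_j^2}{s_{j,\sigma}(x)^4}\leq r.
\end{equation}
Second, let $|Y|\in\Y$ be obtained by replacing the eigenvalues of each $Y_i$ by their absolute values. Then $\|\,|Y_i|v\|_2=\|Y_iv\|_2$ and $|\langle Y_iv,v\rangle|\leq\langle|Y_i|v,v\rangle$ for all $v$, so
\begin{equation}\label{absolute}
\big\|\,|Y|\,\big\|=\|Y\|,\qquad Q_x(Y)\leq Q_x(|Y|).
\end{equation}
Owing to the last term of \eqref{Q}, this inequality is strict unless the $Y_i$ are all positive semidefinite or all negative semidefinite.

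\begin{lemma}\label{operations}
Let $x$ be feasible for a stage. Each of the following operations produces a stage for which $x$ is feasible.
\begin{itemize}
\item[(a)] {\em Shrinking:} replace some $F_i$ by a face of $F_i$ containing $x_i$.
\item[(b)] {\em Releasing:} given $j\notin J$ with $\sum_i\pi_{ij}\leq4$, add $j$ to $J$, with $I_j=[n]$ and $c_j=\tau^{(j)}$.
\item[(c)] {\em Dropping:} given $j\in J$ and $i\in I_j$ with $\pi_{ij}>m_j/B^2$, remove $i$ from $I_j$ and replace $c_j$ by $c_j-x_i^{(j)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $(V+m)/\sqrt m$ is nondecreasing in both variables on the region $0\leq V\leq m$. Operations (a) and (c) preserve $y_j(x)$ and do not increase $V_j(x)$ or $m_j$. Therefore they do not decrease any slack at $x$.

In (a), the space $\Y$ is replaced by a subspace, so $x$ stays feasible. Condition \eqref{untracked} persists, as its right side does not decrease.

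In (b), the left side of \eqref{untracked} vanishes and $m_j\leq4$. We have $y_j(x)=0$, so both new slacks are at least $R-\frac54B\sqrt{m_j}\geq R-\frac52B>3$. By the Cauchy--Schwarz inequality,
\[
\ell_j(Y)^2=\Big(\sum_{i\in[n]}\langle Y_ie_j,\Pi_ie_j\rangle\Big)^2\leq4\sum_{i\in[n]}\|Y_ie_j\|_2^2.
\]
Since $2\cdot3^{-4}\cdot4<1/8$, the two terms added to \eqref{Q} are dominated by the term removed.

In (c), the new mass is $m_j'=m_j-\pi_{ij}$. At any point of $F$, the left side of \eqref{untracked} grows by at most
\[
b_{ij}-a_{ij}\leq\sqrt{\pi_{ij}}\leq\frac{B\pi_{ij}}{\sqrt{m_j}}\leq2B\Big(\sqrt{m_j}-\sqrt{m_j'}\Big),
\]
so \eqref{untracked} is preserved. Let $Q_x'$ be the new form. All summands of $\ell_j(|Y|)$ are nonnegative, and we have removed one of them. Hence \eqref{absolute} gives
\[
Q_x'(Y)\leq Q_x'(|Y|)\leq Q_x(|Y|)\leq\|Y\|^2.\qedhere
\]
\end{proof}

Call a stage {\em reduced} if neither (b) nor (c) applies to it. The heart of the argument is the next statement, which we prove in Section~\ref{segmentproof}.

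\begin{lemma}[Segment Lemma]\label{segment}
In a reduced stage with $r\geq1$, every feasible point in the relative interior of $F$ is the midpoint of two distinct feasible points.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thin}]
Call a tuple of vertices $(z_1,\dots,z_n)$ {\em good} if $\|\sum_iz_i-\tau\|_\infty\leq1110$. We show by induction on $r$ that every feasible point $x$ of a stage is a convex combination of good tuples. This suffices, because the given tuple is feasible for the stage with $F_i=P_i$ and $J=\emptyset$.

Operations (b) and (c) do not change $F$, and they can be performed only finitely many times. Thus we may assume that the stage is reduced.

If $r=0$, then $x$ is a tuple of vertices, $J=[d]$, and all masses vanish. Positivity of the slacks gives $|y_j(x)|<R$. Together with \eqref{untracked}, this yields
\[
\Big|\sum_{i\in[n]}x_i^{(j)}-\tau^{(j)}\Big|\leq R+4B=1110.
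\]

Let $r\geq1$, and let $Z\subseteq F$ be the set of feasible points. If $m_j>0$, then $s_{j,\sigma}$ is bounded away from $0$ on $Z$ by \eqref{average}. If $m_j=0$, then $s_{j,\sigma}$ is constant. It follows that $Z$ is compact. So $x$ is a convex combination of extreme points of $\conv Z$, and these belong to $Z$. By Lemma~\ref{segment}, none of them lies in the relative interior of $F$. After shrinking, each of them is therefore feasible for a stage of smaller dimension, and the induction hypothesis applies.
\end{proof}

\section{Useful Properties of Quadratic Forms}\label{forms}

The Segment Lemma needs two facts from linear algebra. The first is a block version of a trace argument that is common in discrepancy algorithms; compare~\cite{BDG19}.

\begin{lemma}\label{block}
Let $N$ be a positive semidefinite quadratic form on an $r$-dimensional space $T_1\oplus\dots\oplus T_n$. Then there is a subspace of codimension at most $r/2$ on which
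\[
N(u_1+\dots+u_n)\leq2\sum_{i\in[n]}N(u_i),\qquad u_i\in T_i.
\]
\end{lemma}

\begin{proof}
In each $T_i$ choose an $N$-orthogonal basis whose members $v$ have $N(v)\in\{0,1\}$. Basis vectors with $N(v)=0$ lie in the kernel of $N$, since $N$ is semidefinite. Let $\xi$ be the vector of coordinates of $u$ along the other basis vectors. Then $\sum_iN(u_i)=\|\xi\|_2^2$ and $N(u)=\langle A\xi,\xi\rangle$, where $A$ is positive semidefinite with unit diagonal. As $\tr A\leq r$, at most $r/2$ eigenvalues of $A$ exceed $2$. It suffices to require that $\xi$ be orthogonal to the corresponding eigenvectors.
\end{proof}

The second is the usual second order perturbation formula, in the form that we need.

\begin{lemma}\label{perturb}
Let $M(t)$ be a smooth family of self-adjoint operators on a finite dimensional Euclidean space, with largest eigenvalue $\lambda(t)$. Suppose that $\lambda(0)=1$ is simple, with unit eigenvector $Y$. Suppose also that $M'(0)Y$ is orthogonal to every eigenvector of $M(0)$ with eigenvalue greater than $1/2$. Then $\lambda$ is smooth near $0$, and
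\[
\lambda'(0)=0,\qquad\lambda''(0)\leq\langle M''(0)Y,Y\rangle+4\|M'(0)Y\|^2.
\]
\end{lemma}

\begin{proof}
By the implicit function theorem, $\lambda(t)$ is smooth near $0$ and has a smooth unit eigenvector $Y(t)$ with $Y(0)=Y$. We have $\lambda'=\langle M'Y,Y\rangle$, which vanishes at $0$ by assumption, and
\[
\lambda''=\langle M''Y,Y\rangle+2\langle M'Y,Y'\rangle.
\]
Differentiating $MY=\lambda Y$ and $\|Y\|^2=1$ at $0$ gives $(\mathrm{Id}-M)Y'=M'Y$ and $Y'\perp Y$. Expanding in eigenvectors of $M(0)$, we obtain $\|Y'(0)\|\leq2\|M'(0)Y\|$.
\end{proof}

\section{Proof of the Segment Lemma}\label{segmentproof}

\begin{proof}[Proof of Lemma~\ref{segment}]
Let $x$ be a feasible point in the relative interior of $F$. We look for a nonzero $u=(u_1,\dots,u_n)$ in the $r$-dimensional space $T=T_1\oplus\dots\oplus T_n$ such that $x+tu$ is feasible for all small $|t|$. For any $u\in T$ and small $|t|$, this point lies in $F$ and has positive slacks. It satisfies part (i) of feasibility provided that
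\begin{equation}\label{c1}
\sum_{i\in[n]}u_i^{(j)}=0\qquad\text{for all }j\notin J.
\end{equation}
As the stage is reduced, every $j\notin J$ has $\sum_i\pi_{ij}>4$. By \eqref{basic}, there are at most $r/4$ conditions in \eqref{c1}.

Let $M$ be the self-adjoint operator on $\Y$ that represents $Q_x$. If its largest eigenvalue is less than $1$, then any nonzero solution of \eqref{c1} works, by continuity. Assume from now on that the largest eigenvalue equals $1$.

Below, $\alpha=(j,\sigma)$ runs over the pairs with $j\in J$ and $m_j>0$. The other pairs contribute nothing to \eqref{Q}, because $\ell_j$ vanishes on $\Y$ when $m_j=0$. We write $s_\alpha=s_{j,\sigma}(x)$, $m_\alpha=m_j$ and $\ell_\alpha=\ell_j$.

\medskip
\noindent{\em The leading eigenvector.}
An eigenvector with eigenvalue $1$ gives equality in \eqref{absolute}. So its components are all positive semidefinite or all negative semidefinite, and its trace is nonzero. Since every two-dimensional subspace contains a nonzero element of trace zero, the eigenvalue $1$ is simple. Let $Y$ be its unit eigenvector with positive semidefinite components.

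We claim that each $Y_i$ is positive definite on $T_i$. Suppose that $Y_iv=0$ for a unit vector $v\in T_i$. Let $W\in\Y$ have $i$th component $vv^{\mathsf T}$ and all other components zero. Then $\langle MY,W\rangle=\langle Y,W\rangle=0$. On the other hand, the three terms of \eqref{Q} contribute to $\langle MY,W\rangle$ a nonnegative number, zero, and $\tr Y/(8nd)>0$, respectively. This contradiction proves the claim. As $\langle Y_ie_j,e_j\rangle=\langle Y_i\Pi_ie_j,\Pi_ie_j\rangle$, we conclude that
\begin{equation}\label{positive}
\ell_\alpha(Y)>0\qquad\text{for every }\alpha.
\end{equation}

\medskip
\noindent{\em Large eigenvalues.}
For $\alpha=(j,\sigma)$, let $G_\alpha\in\Y$ have components $(\Pi_ie_j)(\Pi_ie_j)^{\mathsf T}$ for $i\in I_j$, and $0$ otherwise. Then $\ell_\alpha=\langle G_\alpha,\cdot\rangle$. Since the stage is reduced,
\[
\|G_\alpha\|^2=\sum_{i\in I_j}\pi_{ij}^2\leq\frac{m_\alpha^2}{B^2}.
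\]
Write $M=M_1+M_0$, where $M_1=\sum_\alpha s_\alpha^{-4}\,G_\alpha\otimes G_\alpha$. The operator $M_0$ does not depend on $x$, and its spectrum lies in $[0,1/4]$. By \eqref{average}, $\tr M_1\leq r/B^2$, so at most $4r/B^2$ eigenvalues of $M_1$ exceed $1/4$. By the min-max principle, at most $4r/B^2$ eigenvalues of $M$ exceed $1/2$.

We also note that for any real numbers $\gamma_\alpha$,
\begin{equation}\label{bessel}
\Big\|\sum_\alpha\gamma_\alpha G_\alpha\Big\|^2\leq\sum_\alpha\gamma_\alpha^2s_\alpha^4.
\end{equation}
Indeed, pair the sum with a unit vector $W\in\Y$, apply the Cauchy--Schwarz inequality, and use $\sum_\alpha s_\alpha^{-4}\ell_\alpha(W)^2\leq Q_x(W)\leq1$.

\medskip
\noindent{\em The choice of direction.}
Expanding \eqref{slack}, we find for $\alpha=(j,\sigma)$ that
\begin{equation}\label{expansion}
s_{j,\sigma}(x+tu)=s_\alpha+t\,L_\alpha(u)+t^2\frac{B}{\sqrt{m_\alpha}}\,S_\alpha(u),
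\end{equation}
where
\[
L_\alpha(u)=-\sum_{i\in I_j}\Big(\sigma+B\,\frac{a_{ij}+b_{ij}-2x_i^{(j)}}{\sqrt{m_j}}\Big)u_i^{(j)},\qquad S_\alpha(u)=\sum_{i\in I_j}\big(u_i^{(j)}\big)^2.
\]
For $i\in I_j$ we have $|a_{ij}+b_{ij}-2x_i^{(j)}|\leq\sqrt{\pi_{ij}}\leq\sqrt{m_j}/B$. Hence the coefficients of $L_\alpha$ are at most $2$ in absolute value.

Let $M(t)$ represent $Q_{x+tu}$. By \eqref{expansion},
\begin{align}
M'(0)Y&=-4\sum_\alpha s_\alpha^{-5}L_\alpha(u)\,\ell_\alpha(Y)\,G_\alpha,\label{first}\\
\langle M''(0)Y,Y\rangle&=\sum_\alpha\ell_\alpha(Y)^2\Big(20s_\alpha^{-6}L_\alpha(u)^2-\frac{8B}{\sqrt{m_\alpha}}\,s_\alpha^{-5}S_\alpha(u)\Big).\label{second}
\end{align}
Call $\alpha$ {\em dangerous} if $s_\alpha<\sqrt{m_\alpha}/2$. By \eqref{average}, at most $r/16$ pairs are dangerous. Put
\[
\omega_\alpha=\frac{\ell_\alpha(Y)^2}{s_\alpha^5\sqrt{m_\alpha}},\qquad N(u)=\sum_\alpha\omega_\alpha L_\alpha(u)^2,\qquad S(u)=\sum_\alpha\omega_\alpha S_\alpha(u).
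\]
All $\omega_\alpha$ are positive by \eqref{positive}. The bound on the coefficients of $L_\alpha$ gives $\sum_iN(u_i)\leq4S(u)$, where $u_i$ is regarded as an element of $T$ whose other components are zero.

In addition to \eqref{c1}, we impose the following conditions on $u$:
\begin{itemize}
\item[(A)] $L_\alpha(u)=0$ for every dangerous $\alpha$;
\item[(B)] the vector \eqref{first} is orthogonal to all eigenvectors of $M$ with eigenvalue above $1/2$;
\item[(C)] $u$ lies in the subspace given by Lemma~\ref{block} for $N$, so that $N(u)\leq8S(u)$.
\end{itemize}
These conditions are linear and homogeneous in $u$. Together with \eqref{c1}, their number is at most
\[
\Big(\frac14+\frac1{16}+\frac4{B^2}+\frac12\Big)r<r.
\]
Thus they have a nonzero solution $u$, which we now fix.

\medskip
\noindent{\em The second derivative.}
Let $\lambda(t)$ be the largest eigenvalue of $M(t)$. By \eqref{bessel} and \eqref{first},
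\[
\|M'(0)Y\|^2\leq16\sum_\alpha s_\alpha^{-6}\ell_\alpha(Y)^2L_\alpha(u)^2.
\]
Condition (B) allows us to apply Lemma~\ref{perturb}. With \eqref{second}, it gives $\lambda'(0)=0$ and
\begin{align*}
\lambda''(0)&\leq84\sum_\alpha\frac{\sqrt{m_\alpha}}{s_\alpha}\,\omega_\alpha L_\alpha(u)^2-8B\,S(u)\\
&\leq168\,N(u)-8B\,S(u)\\
&\leq(1344-8B)\,S(u)=-16\,S(u).
\end{align*}
The second line uses (A), and the third uses (C).

If $S(u)>0$, then $\lambda(t)\leq1$ for small $|t|$. If $S(u)=0$, then every $S_\alpha(u)$ vanishes, and so does every $L_\alpha(u)$. In that case $M(t)$ is constant by \eqref{expansion}. Either way, $x+tu$ is feasible for all small $|t|$.
\end{proof}

\section{Sharpness of the Estimates}\label{lower}

It remains to prove the lower bounds in Theorems~\ref{main} and~\ref{budgets}. We use Hadamard matrices, the classical source of lower bounds in discrepancy theory (see~\cite{Sp85}). The additional difficulty is that agents may be priced out of the market.

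Let $h\geq2$ be a power of $2$, and let $H$ be an $h\times h$ matrix with entries $\pm1$ and orthogonal columns. There are $2h$ goods $(j,\sigma)$, where $j\in[h]$ and $\sigma=\pm1$, each with supply $h/2$. Agent $i\in[h]$ chooses among the empty bundle and the two bundles
\[
A_i^{\pm}=\big\{(j,\pm H_{ji}):\ j\in[h]\big\},
\]
which partition the set of goods.

\begin{prop}\label{hadamard}
Suppose that nonnegative prices and a choice of bundles satisfy \eqref{clearing}. Suppose also that every agent pays at most $1+1/h$, and that agent $i$ buys nothing only if both $A_i^+$ and $A_i^-$ cost at least $1$. Then $E\geq(\sqrt h-2)/4$.
\end{prop}

\begin{proof}
We may assume that $E\leq h/2$. Let $\nu$ be the number of agents who buy nothing. If $\nu>0$, then the prices of all goods add up to at least $2$. At least $h/2-E$ units are sold of each good with positive price. Counting the total expenditure in two ways, we get
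\[
h-2E\leq(h-\nu)(1+1/h)\leq h-\nu+1.
\]
Hence $\nu\leq2E+1$, which is also true when $\nu=0$.

Let $\varepsilon_i=\pm1$ if agent $i$ buys $A_i^\pm$, and $\varepsilon_i=0$ if she buys nothing. The demand for good $(j,\sigma)$ is $\big(h-\nu+\sigma(H\varepsilon)^{(j)}\big)/2$. Since $\|H\varepsilon\|_2^2=h(h-\nu)$, some good has excess demand at least $(\sqrt{h-\nu}-\nu)/2$. Therefore $\sqrt{h-\nu}\leq2E+\nu\leq4E+1$, and
\[
h\leq(4E+1)^2+2E+1\leq(4E+2)^2.\qedhere
\]
\end{proof}

For Theorem~\ref{main}, let $h$ be the largest power of $2$ not exceeding $\Delta$. Give agent $i$ quasilinear utility, with value $1$ for $A_i^\pm$ and value $0$ for the empty bundle. Every bundle has at most $\Delta$ goods, so these are $\Delta$-substitutes preferences. Every equilibrium with error $E$ meets the hypotheses of Proposition~\ref{hadamard}. As $h>\Delta/2$, we obtain
\[
E\geq\frac{\sqrt{\Delta/2}-2}{4}\geq\frac{\sqrt\Delta}{6}-\frac12.
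\]

For Theorem~\ref{budgets}, choose $h$ in the same way with $k$ in place of $\Delta$, and let agent $i$ rank $A_i^+$ first, $A_i^-$ second and the empty bundle last. All budgets lie in $[1,1+1/h]$, so Proposition~\ref{hadamard} applies again. This completes the proofs of both theorems.

\end{document}
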